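\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\newtheorem{que}[equation]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cZ}{\mathcal Z}
\newcommand{\opn}{\operatorname}\newcommand{\Perf}{\opn{Perf}}\newcommand{\HH}{\opn{HH}}
\newcommand{\NS}{\opn{NS}}\newcommand{\Hom}{\opn{Hom}}\newcommand{\RHom}{\opn{RHom}}
\newcommand{\SO}{\opn{SO}}\newcommand{\td}{\sqrt{\opn{td}}}

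\title[Twisted Quantizations of Hyperk\"ahler Varieties]{A Torelli Theorem for Twisted Quantizations of Hyperk\"ahler Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler variety of arbitrary deformation type. We study the twisted deformations of $\OO_X$ that are polarized by a finite set of line bundles. Suitable polarizations exist whenever $X$ has Picard number at least $2$ and $b_2(X)\geq 5$. We prove that these formal quantizations come from an algebraic family of smooth and proper DG categories, that the base of the family is \'etale over an orthogonal Shimura variety, and that a general member is determined by its period. Thus the quantization continues to a single valued function on a dense open subset of a hermitian symmetric domain, invariant under an arithmetic group.
\end{abstract}

\maketitle
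\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Formal and Algebraic Quantization}
Following Kontsevich \cite{Ko}, Yekutieli \cite{Ye} classified the twisted associative deformations of a smooth variety by its twisted Poisson deformations. This is a statement about formal power series. It does not say whether a quantization makes sense at a nonzero value of the Planck constant, or what the global moduli space is. For the projective plane the answer is the family of Sklyanin algebras, and the Planck constant becomes a point on an elliptic curve.

The questions at the end of \cite{Ye} single out projective symplectic varieties. Here the usual route to algebraization is closed: the powers of an ample line bundle do not all survive a deformation with symplectic bracket, even to first order. We show that there is nevertheless a global algebraic theory, governed by periods.

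Throughout, $X$ is a complex projective hyperk\"ahler (i.e.\ irreducible symplectic) variety of dimension $2n$, with symplectic form $\sigma$, Beauville--Bogomolov form $q$ and second Betti number $b$.

\subsection{Polarizations}
By \cite{NW} there are positive rational numbers $c,r$ such that
\begin{equation}\label{eq:NW}
\textstyle\int_X e^{x}\td=c\,(q(x)+2r)^n,\qquad x\in H^2(X,\C).
\end{equation}
The extended Mukai lattice is $\tilde H=\Q e\oplus H^2(X,\Q)\oplus\Q f$, where $e,f$ are isotropic and orthogonal to $H^2$, and $(e,f)=-1$. For $\lambda\in H^2$ put
\[ v(\lambda):=e+\lambda+\bigl(r+\tfrac12q(\lambda)\bigr)f,\]
and for a line bundle $L$ put $v(L):=v(c_1(L))$.

Let $T_L$ be the functor $E\mapsto\opn{Cone}(\RHom(L,E)\otimes L\to E)$. We call a sequence of line bundles $L_0,\dots,L_N$ \emph{generating} if the Fourier--Mukai kernel $K$ of $T_{L_0}\circ\dots\circ T_{L_N}$ satisfies $\Hom(\OO_{\rm diag},K)=0$.

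\begin{dfn}\label{dfn:pol}
A \emph{polarization} of $X$ is a finite set of line bundles $\{L_i\}$ with these properties.
\begin{enumerate}
\item It contains a generating sequence, $L_0=\OO_X$, and $L_1$ is ample.
\item The span $\Lambda\subset\tilde H$ of the $v(L_i)$ does not contain $f$.
\item The space $V:=\Lambda^\perp$ is nondegenerate of signature $(2,m)$, with $m\geq2$.
\end{enumerate}
\end{dfn}

Note that $m=b-\dim\Lambda$. Polarizations exist if $X$ has Picard number at least $2$ and $b\geq5$ (Proposition \ref{prop:exist}). In particular they exist in every deformation class with $b\geq 5$.

\begin{thm}[Algebraization]\label{thm:A}
Given a polarization, there is a smooth connected pointed variety $(S,o)$ of dimension $m$ and a family $\cC$ of smooth and proper DG categories over $S$, whose completion at $o$ is the category of perfect complexes on the universal twisted deformation of $\OO_X$ to which all the $L_i$ lift. The commutative deformations form a smooth divisor $D\subset S$ through $o$, and normal to $D$ the first order bracket is symplectic.
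\end{thm}

\subsection{Periods}
The periodic cyclic homology of $\cC$ is a flat bundle, with fiber $H^{\rm ev}(X,\C)$ at $o$. Its last Hodge quotient has rank one, so it defines a linear functional $\tau_s$ up to a scalar. Let $\DD$ be the component of
\[\{[\ell]\in\mathbb P(V_\C)\mid(\ell,\ell)=0,\ (\ell,\bar\ell)>0\}\]
that contains $[\sigma]$.

\begin{thm}[Arithmeticity]\label{thm:B}
For $s$ near $o$ there is a point $\ell(s)\in\DD$ such that $\tau_s(e^\lambda\td)$ is proportional to $(\ell(s),v(\lambda))^n$, as a function of $\lambda\in H^2(X,\C)$. After replacing $S$ by an \'etale neighborhood of $o$, the map $\ell$ continues to the universal cover of $S$, its monodromy is a torsion free arithmetic group $\Gamma\subset\SO(V)$, and
\[\opn{per}:S\to\cM:=\Gamma\backslash\DD\]
is an \'etale morphism of algebraic varieties.
\end{thm}

No lattice and no polarization on periodic cyclic homology is given in advance, so the proof has to produce both on $V$.

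\subsection{The Torelli Theorem}
Our main result is the following.

\begin{thm}[Torelli]\label{thm:C}
There is a dense Zariski open set $\cM^\circ\subset\opn{per}(S)$ such that $\cC_s$ and $\cC_{s'}$ are equivalent whenever $\opn{per}(s)=\opn{per}(s')\in\cM^\circ$.

Moreover, the points $s$ for which $\cC_s\cong\Perf(Y,\cB)$, with $Y$ hyperk\"ahler and $\cB$ an Azumaya algebra, are dense in $S$ for the analytic topology.
\end{thm}

Write $\ell=e-\theta+\frac12q(\theta)f$. Then $\theta\in H^2(X,\C)$ has a simple pole along $D$, with polar part a multiple of $\sigma$. The theorem says that the quantization, up to equivalence, is a single valued function of $\theta$ outside a proper analytic subset of the period domain. It is invariant under the group $\Gamma$, which acts on $\theta$ by M\"obius transformations.

The second assertion is the tool for proving the first. Near the reduction of $D$ modulo a large prime we find a divisor, of characteristic $0$, over which the quantized algebra is finite over its center. Ratner's theorem shows that such divisors come close to every point and every real direction. Along each of them the commutative Torelli theorem is available, and this rules out branching.

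\subsection{Discussion of Related Work}
Noncommutative and gerby deformations of K3 categories were studied to first order by Toda \cite{Td}. Markman and Mehrotra \cite{MM} realized them in families by deforming Hilbert schemes of points. Many families of K3 categories, and of noncommutative abelian surfaces, are now known; see the surveys \cite{Pe,BMS}. Those constructions use the geometry of particular deformation types. Hyperk\"ahler categories in general were introduced in \cite{Ab}. We know of no earlier algebraic moduli space or Torelli theorem for quantizations of an arbitrary hyperk\"ahler variety. The closest model for the symmetry group $\Gamma$ is the theorem of Rieffel and Schwarz on noncommutative tori \cite{RS}.

The lattice $\tilde H$ and the vectors $v(L)$ are due to Taelman, Beckmann and Markman \cite{Ta,Be,Ma}. Deforming a variety through a sequence of line bundles goes back to Bondal and Polishchuk \cite{BP}, and our generation argument is a variant of the one in \cite{Or}. Section \ref{sec:p} is inspired by Bezrukavnikov and Kaledin \cite{BeK}. The principle that many totally geodesic subvarieties force arithmeticity is familiar from \cite{BFMS}, though we use harmonic metrics instead of superrigidity.

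\section{Background on Families of Categories}\label{sec:back}

By a \emph{family} over a base we mean a smooth, proper, idempotent complete pretriangulated DG category over it. Over a complete local ring $(R,\m)$, a \emph{formal family} is a compatible system of families over the rings $R/\m^k$. We use three standard facts.

\smallskip
\textbf{(H) Hodge theory.} Over a smooth or formally smooth complex base, $H:=\opn{HP}_0$ is a vector bundle filtered by subbundles $F^i$, with $F^i/F^{i+1}=\HH_{2i}$ \cite{Mt}. It has a flat connection that shifts the filtration by one, and acts on the graded pieces by the Kodaira--Spencer class in $\HH^2$ \cite{Ge,PVV}. The class of an object is a flat section of $F^0$. The Mukai pairing is flat, and $(F^i)^\perp=F^{1-i}$ \cite{Sh}. For a smooth projective family with an Azumaya algebra, restriction of scalars identifies $H$ with even de Rham cohomology \cite{We,CW}. For $\Perf(X)$ we rescale this identification by $\td$. The class of $E$ is then $\opn{ch}(E)\td$, and the pairing is $\int x^\vee y$, where $\vee$ is $(-1)^i$ on $H^{2i}$ \cite{Rm}.

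\smallskip
\textbf{(R) Rigid objects.} Let $P$ be an object of one fiber, with $\opn{Ext}^{<0}(P,P)=\opn{Ext}^1(P,P)=0$ and $\Hom(P,P)=\C$. By \cite{TV} there is a pointed scheme, unramified and of finite type over the base, over which $P$ extends, and whose completion is the formal locus where $P$ lifts. This applies also to the kernel of an equivalence, provided that $\HH^{<0}=\HH^1=0$ and $\HH^0=\C$.

\smallskip
\textbf{(O) Obstructions.} Along a square zero extension with ideal $I$, the obstruction to lifting an object $P$ lies in $\opn{Ext}^2(P,P\otimes I)$ \cite{Lw}. For the diagonal bimodule and a small extension, it is a class in $\HH^2\otimes I$ that measures the difference between two lifts of a family.

\smallskip
Let $\cB$ be an Azumaya algebra on $X$. The category $\Perf(X,\cB)$ has $\HH^0=\C$, $\HH^1=0$, and
\[\HH^2=H^2(\OO_X)\oplus H^1(\mathcal T_X)\oplus H^0(\textstyle\bigwedge^2\mathcal T_X),\]
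of dimension $b$. We write its elements as $\xi=(\beta,\mu,\pi)$.

\begin{prop}\label{prop:univ}
There is a twisted deformation of $\OO_X$ over $R_X=\C[[t_1,\dots,t_b]]$ which, tensored with the gerbe of $\cB$, gives a formal family deforming $\Perf(X,\cB)$ with bijective Kodaira--Spencer map. Every formal family deforming $\Perf(X,\cB)$ is pulled back from it.
\end{prop}

\begin{proof}
By \cite{Ye}, twisted deformations are classified by descent data in the \v{C}ech cosimplicial Lie algebra of polyvector fields. These are the Maurer--Cartan classes of its totalization \cite{Ba}, which is homotopy abelian by \cite{BaK}. This gives the deformation over $R_X$. Being given by polydifferential operators, it extends to the \'etale site and can be tensored with the $\mu_k$-gerbe of $\cB$. Over artinian quotients the resulting categories are compactly generated (see \cite{LV,To2}), so they form families. The last assertion follows from (O) by induction over small extensions, since $R_X$ is formally smooth with tangent space $\HH^2$.
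\end{proof}

\section{Formal Periods}

We work over $R=R_X$ and trivialize $H$ by the connection. Let $\tau:H\to H/F^{1-n}\cong R$ be the projection. For an object $P$ of the closed fiber, $\tau(P)$ denotes its value on the constant class of $P$. By (H),
\begin{equation}\label{eq:grif}
\text{every $k$-th derivative of $\tau$ annihilates }F^{k+1-n}.
\end{equation}
Since the canonical bundle is trivial, the pairing $\HH^2\times\HH_{2-2n}\to\HH_{-2n}=\C$ is perfect. This gives:

\begin{lem}\label{lem:emb}
The map $[\tau]:\opn{Spf}R\to\mathbb P(H^*)$ is a formal closed embedding. The annihilator $E$ of $F^{2-n}$ has rank $b+1$, and it is spanned by $\tau$ and its first derivatives.
\end{lem}

We need two kinds of smooth hypersurfaces in $\opn{Spf}R$. The first is the locus where the local algebras are commutative. It has a single equation, with linear term $\pi$, because the obstruction to commutativity lies in the line $H^0(\bigwedge^2\mathcal T_X)$. Over it, a simple $\cB$-module supported at a point lifts.

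The second, for $\cB=\OO_X$, is the locus where a line bundle $L$ of class $\lambda$ lifts. It has a single equation, because $\opn{Ext}^1(L,L)=0$ and $\opn{Ext}^2(L,L)=\C$. Up to signs its linear term is
\begin{equation}\label{eq:ob}
\opn{ob}_\xi(L)=\beta+\mu\lrcorner\lambda+\tfrac12\pi\lrcorner\lambda^2;
\end{equation}
see \cite{Td,Ma}. For $\pi\neq0$ the last term is $q(\lambda)$ times a nonzero class independent of $\lambda$.

\begin{lem}\label{lem:order}
Let $P$ be a simple module supported at a point, or a line bundle, and let $g$ be the equation of the corresponding hypersurface. Then $\tau(P)$ is a unit times $g^n$, and its initial form is a constant times $\opn{ob}_\xi(P)^n$.
\end{lem}

\begin{proof}
The class of $P$ lies in $F^0$ modulo $g$. By \eqref{eq:grif} the derivatives of $\tau(P)$ of order less than $n$ vanish modulo $g$, so $g^n$ divides $\tau(P)$. The $n$-th derivative at the origin in direction $\xi$ is $\pm\xi^n\cdot[P]\in\HH_{-2n}$. This is the Serre trace of $\opn{ob}_\xi(P)^n\in\opn{Ext}^{2n}(P,P)$. It is not identically zero, since $\bar\sigma^n\neq0$ and $\sigma^{-1}$ is nondegenerate at every point.
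\end{proof}

For the rest of this section $\cB=\OO_X$. We view $\tau$ as an element of $H^{\rm ev}(X,\C)\otimes R$, by $\tau(y)=\int\tau y$. Its component in $H^0$ is denoted by $\tau_0$. At the origin $\tau=\sigma^n$.

\begin{lem}\label{lem:lin}
There is a linear map $\psi:\C e\oplus\NS(X)_\C\oplus\C f\to\m$, injective modulo $\m^2$, such that
\[\tau(e^\lambda\td)=\psi(v(\lambda))^n\quad\text{for all }\lambda\in\NS(X)_\C.\]
The linear term of $\psi(f)$ is a multiple of $\pi$, and $\tau_0$ is a nonzero constant times $\psi(f)^n$.
\end{lem}

\begin{proof}
The left side is a polynomial $P(\lambda)$ of degree at most $2n$, with top part $c\tau_0q(\lambda)^n$. For integral $\lambda$, Lemma \ref{lem:order} gives a unique expansion $P(\lambda)=(\psi_1+\psi_2+\cdots)^n$. Here $\psi_k(\lambda)$ is a form of degree $k$ in $t$, and $\psi_1$ is a fixed multiple of \eqref{eq:ob}.

We claim that each $\psi_k$ is a combination of $1$, linear forms in $\lambda$, and $q(\lambda)$. Assume this for smaller indices. The part of degree $n+k-1$ in $t$ of $P-(\psi_1+\dots+\psi_{k-1})^n$ is a polynomial in $\lambda$ of degree at most $2n$, with top part a multiple of $q^n$. At integral $\lambda$ it equals $n\psi_1^{n-1}\psi_k$. Divide it by $\psi_1^{n-1}$ as a polynomial in $\beta$. The remainder vanishes at all integral $\lambda$, hence identically. So $\psi_k$ is a polynomial in $\lambda$, and comparing top parts proves the claim.

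Thus $\sum\psi_k$ is a linear function of $v(\lambda)$. The remaining assertions follow from \eqref{eq:ob} and the top part of $P$.
\end{proof}

\begin{lem}\label{lem:tan}
If $\lambda\in\NS(X)$, then $\lambda\tau\in E$ and $\int\lambda^{2n-2}\tau\tau^\vee=0$.
\end{lem}

\begin{proof}
Tensoring with a line bundle of class $\lambda$ is an autoequivalence, and it acts on $H$ by $e^\lambda$. By Proposition \ref{prop:univ} the image of $[\tau]$ is invariant under $e^{k\lambda}$ for all integers $k$. To each finite order this is a polynomial condition on $k$, so the image is tangent to the vector field $\lambda$. Hence $\lambda\tau=\partial\tau$ for a first order differential operator $\partial$ on $R$, and $\lambda\tau\in E$.

It follows that $\lambda^{2n-2}\tau=\partial^{2n-2}\tau$ annihilates $F^{n-1}$. This subbundle contains $\tau^\vee$, which spans $(F^{1-n})^\perp=F^n$.
\end{proof}

\section{Algebraization}

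\begin{prop}\label{prop:exist}
If $X$ has Picard number at least $2$ and $b\geq5$, then it has a polarization with $m=b-3$.
\end{prop}

\begin{proof}
Take an ample class $h$ and a nonzero $y\in\NS(X)$ orthogonal to it, so $q(y)<0$. In the plane they span, the conic $q(\lambda)=2(\lambda,y)$ passes through $0$ with tangent direction $h$. So it has rational points $0=\lambda_0,\lambda_1,\dots,\lambda_N$, with $N=4n$, such that all the differences $\lambda_i-\lambda_{i-1}$ are ample. Multiply $y$ and the $\lambda_i$ by a large and divisible integer, and let $L_i$ have class $\lambda_i$.

The kernel of $T_L$ is $\mathcal I_{\rm diag}\otimes(L^{-1}\boxtimes L)[1]$. Hence, up to a line bundle, $K[-N-1]$ is the direct image from $X^{N+2}$ of a fixed bounded complex in degrees $\leq0$, twisted on the middle factors by the $L_i\otimes L_{i-1}^{-1}$. By Serre vanishing $K$ lies in degrees $<-4n$. As $\dim(X\times X)=4n$, the sequence is generating.

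The space $\Lambda$ has basis $h$, $e+rf$, $y+q(y)f$, so $f\notin\Lambda$. The first vector is positive and orthogonal to the other two. The Gram determinant of those two is $-q(y)(2r+q(y))$, which is negative after our scaling. So $\Lambda$ has signature $(2,1)$.
\end{proof}

Fix a polarization. Let $M\subset H^2(X,\Q)$ be the span of the $c_1(L_i)$, and let $T$ be its orthogonal complement in $H^2(X,\Q)$. Then $\Lambda+\Q f=\Q e\oplus M\oplus\Q f$, so there is an orthogonal decomposition
\[V=T\oplus\Q\delta,\qquad(\delta,\delta)<0,\quad(\delta,f)\neq0.\]
The space $\Lambda$ has two positive directions and contains the negative vector $v(\OO_X)$. Hence $\dim M=\dim\Lambda-1\geq2$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The $L_i$ generate $\Perf(X)$. Indeed, for a quasi-coherent complex orthogonal to all of them, the natural map to its transform by $K$ is both invertible and zero.

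By Lemmas \ref{lem:order} and \ref{lem:lin}, the locus where all the $L_i$ lift is given by $R_\Lambda:=R_X/(\psi(\Lambda))$, a power series ring in $m$ variables. The lifts generate over each artinian quotient. The limit $A$ of their DG endomorphism algebras is proper over $R_\Lambda$.

Let us show that $A$ is smooth. The cones that define $K$ make sense over $A$. They give a map of bimodules $A\to\tilde K$ with perfect fiber. The complex $\RHom_{A^e}(A,\tilde K)$ is derived complete, with reduction $\RHom(\OO_{\rm diag},K)$. So it is perfect over $R_\Lambda$, and its $H^0$ vanishes. Hence the bimodule $A$ is a summand of a perfect one.

By \cite{To1} the algebra $A$, with the generators $L_i$, descends to a smooth and proper algebra over a finitely generated subalgebra $B\subset R_\Lambda$. By Artin approximation, the inclusion of $B$ agrees modulo $\m^2$ with a map to the coordinate ring of an \'etale neighborhood $(S,o)$ of $0\in\mathbb A^m$. Let $\cC$ be the resulting family. Its completion is pulled back along a map $R_\Lambda\to\widehat\OO_{S,o}$. This map is bijective modulo $\m^2$, hence bijective.

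Finally take a smooth projective family $\mathcal X\to D$, with line bundles $L_i$, that is universal at $X$ among commutative deformations of $(X,\{L_i\})$. Its base is smooth of dimension $m-1$. Apply (R) to the identity of $\Perf(X)$ over $D\times S$. After \'etale localization, $D$ becomes a closed divisor in $S$, and $\cC|_D\cong\Perf(\mathcal X)$ compatibly with the $L_i$. Since $f\notin\Lambda$, the form $\pi$ is nonzero on the tangent space of $S$ at $o$. So the bracket normal to $D$ is a nonzero multiple of $\sigma^{-1}$.
\end{proof}

\begin{setup}\label{setup}
From now on $(S,o,\cC,D)$ is any datum with the properties in Theorem \ref{thm:A}, with lifts of the $L_i$ that generate $\cC$. We allow ourselves to replace it by \'etale neighborhoods of $o$. We assume that $S$ and $D$ are connected and affine, and that $D$ has an equation $\hbar$. We write $X_x$ for the variety over $x\in D$, and $U$ for a small ball around $o$, on which $H$ is trivialized by the connection.
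\end{setup}

\section{The Period Quadric}

Let $\cQ\subset\mathbb P(\tilde H_\C)$ and $\cQ_V\subset\mathbb P(V_\C)$ be the quadrics of isotropic lines. Verbitsky's description of the subring generated by $H^2$ (see \cite{Ve1,Ta}) says that
\[\nu:[e-\theta+\tfrac12q(\theta)f]\mapsto[e^\theta]\]
extends to the embedding of $\cQ$ in $\mathbb P(H^{\rm ev}(X,\C))$ by the complete system $|\OO(n)|$. Taking limits gives $\nu(f)=[\text{point}]$, and $\nu(\sigma+tf)=[\sigma^ne^{-t\eta}]$ for isotropic $\sigma\in H^2$ and any $\eta\in H^2$ with $(\sigma,\eta)=1$.

\begin{thm}\label{thm:quadric}
After shrinking $U$, there is an invertible class $a\in H^{\rm ev}(X,\C)$ and an open embedding $\ell:U\to\DD$ with these properties.
\begin{enumerate}
\item $[\tau]=a\cdot\nu(\ell)$.
\item $\tau(e^\lambda\td)$ is proportional to $(\ell,v(\lambda))^n$ as a function of $\lambda\in H^2(X,\C)$.
\item For $x\in U\cap D$, the point $\ell(x)$ is the period of $X_x$.
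\end{enumerate}
\end{thm}

\begin{proof}
For $x\in U\cap D$, the completion of $\cC$ at $x$ is pulled back from $R_{X_x}$. So by Lemmas \ref{lem:lin} and \ref{lem:tan} the following closed analytic conditions hold formally at $x$, and hence on all of $U$:
\begin{enumerate}
\item[(a)] $\lambda\tau\in E$ for $\lambda\in\NS(X_x)$;
\item[(b)] the function $\tau(e^\lambda\td)$ on $\NS(X_x)_\C$ is the $n$-th power of a polynomial.
\end{enumerate}
Since $\dim D\geq1$, the union of the spaces $\NS(X_x)_\Q$ contains $M$ plus the rational points of an open cone in $T_\R$. So it is Zariski dense in $H^2(X,\C)$, and (a) holds for every $\lambda\in H^2(X,\C)$.

As $f\notin\Lambda$, the function $\tau_0$ is not identically zero. Where it is nonzero, write uniquely $\tau=\tau_0e^\theta a$, with $\theta\in H^2$ and $a=1+a_4+a_6+\cdots$, $a_i\in H^i$. There $\tau$ and $H^2\tau$ span a space of dimension $b+1$, which must be $E$. The derivatives of $\tau$ lie in $E$. So the derivatives of $a$ lie in $\C a+H^2a$. They have no components of degree $0$ or $2$, so they vanish, and $a$ is constant.

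Thus $[\tau]$ maps $U$ into $a\cdot\nu(\cQ)$. This defines a holomorphic map $\ell:U\to\cQ$ satisfying (1), which is an immersion by Lemma \ref{lem:emb}. At $x\in D$ we have $\nu(\ell)=[a^{-1}\sigma_x^n]$. The components of degree at most $2n+2$ show that $\ell=[\sigma_x]$, which is (3).

Now put $P(z):=\int e^za\td$. Fix a value of $\theta$, and $\mu\in M$ with $P(\theta+\mu)\neq0$. By (b), $P$ is an $n$-th power on a Zariski dense set of lines through $\theta+\mu$. So the Taylor series of $P^{1/n}$ at this point stops in degree $2$. The part of $P$ of degree $2n$ is $cq^n$, and the part of degree $2n-1$ vanishes. Hence $P=c(q+2r')^n$ for some $r'\in\C$.

For an ample class $h$, Lemma \ref{lem:tan} gives
\[\textstyle 0=\int h^{2n-2}aa^\vee=2\int h^{2n-2}a_4.\]
Comparing $P(th)$ with \eqref{eq:NW} in degree $2n-2$, we get $r'=r$. Since $(\ell,v(\lambda))=-\frac12(q(\theta+\lambda)+2r)$, this proves (2).

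All the $\tau(L_i)$ vanish on $S$, so $\ell$ takes values in $\cQ_V$. This quadric has dimension $m$, so $\ell$ is an open embedding into $\DD$ near $o$.
\end{proof}

By analytic continuation, (1) defines a holomorphic map $\ell:\tilde S\to\cQ_V$ on the universal cover. The monodromy of $H$ preserves the Zariski closure $a\cdot\nu(\cQ_V)$ of the image of $[\tau]$. So $\ell$ is equivariant for a representation
\[\rho:\pi_1(S)\to\opn{Aut}(\cQ_V)=\opn{PO}(V_\C).\]
Finitely generated linear groups are residually finite, so after a finite \'etale cover $\rho$ lifts to $\SO(V_\C)$. It has two properties.

\smallskip
\textbf{(M1)} Up to signs, $\pi_1(D)$ fixes $\delta$ and acts on $T$ by the monodromy of $\mathcal X$. This follows from (3). The period map of $D$ is dominant, so this monodromy group is arithmetic, and $T_\C$ is irreducible.

\smallskip
\textbf{(M2)} Let $x\in U\cap D$, let $L$ be a line bundle on $X_x$, and suppose that the orthogonal projection $w$ of $v(L)$ to $V$ is nonzero. By Lemma \ref{lem:order} and (2), the locus where $L$ lifts is $(\ell,w)=0$. By (R), this germ is the image of a smooth connected quasi-projective variety $C_L\to S$. The group $\pi_1(C_L)$ preserves the linear span $w^\perp$ of the periods of $C_L$. So it fixes $w$ up to sign.

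\section{Arithmetic Monodromy}

For $s\in U$, let $N_s\subset V_\R$ be the negative definite subspace orthogonal to $\ell(s)$.

\begin{lem}\label{lem:dense}
Let $x\in U\cap D$ be a point where $X_x$ has maximal Picard number. Then the vectors $w$ in \textup{(M2)} are dense in $\mathbb P(N_x)$. Such points $x$ are dense in $U\cap D$.
\end{lem}

\begin{proof}
The last assertion is the density of rational positive planes in $T_\R$. At such a point, $N_x$ is spanned by $\delta$ and $T\cap\NS(X_x)$. Fix $0\neq t\in T\cap\NS(X_x)$, and orthogonal integral classes $h,y\in M$ with $q(h)>0>q(y)$. For $\lambda=kt+ih+jy$ we have
\[w=kt+\kappa\bigl(Q_1(i)-Q_2(j)-k^2|q(t)|\bigr)\delta,\]
where $\kappa\neq0$, and $Q_1,Q_2$ are fixed quadratic polynomials with positive leading coefficients. Let $u\in\R$ and let $k$ be large. First choose $i$ so that $Q_1(i)$ exceeds $k^2|q(t)|+uk$ by $O(k)$. Then choose $j$ so that $Q_2(j)$ equals this excess up to $O(\sqrt k)$. The vectors $w/k$ tend to $t+\kappa u\delta$.
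\end{proof}

We use the following theorem of Mochizuki \cite[Part 5]{Mo}. A semisimple local system on a smooth quasi-projective variety has a tame, purely imaginary, pluriharmonic metric. Such metrics are real analytic, and they are preserved by algebraic pullback. On an irreducible local system the metric is unique up to a scalar. In general the isotypic components are orthogonal, and the metric is constant on the multiplicity spaces. Hodge metrics are of this kind.

\begin{prop}\label{prop:rat}
We have $\ell(\tilde S)\subset\DD$. After a finite \'etale cover, $\rho$ takes values in $\SO(V)$, the group of rational points.
\end{prop}

\begin{proof}
Let $\rho'$ be the conjugate of $\rho$ by an automorphism of $\C$, possibly the identity. It also satisfies (M1) and (M2), since these involve only rational data. Its only possible proper invariant subspaces are $T_\C$ and $\C\delta$, and each is the orthogonal complement of the other. So $\rho'$ is semisimple. Let $\mathsf h$ be a harmonic metric for it, scaled on the irreducible summands so that the bilinear form is an isometry $V_\C\to V_\C^*$.

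Let $\mathsf h_0$ be the Hodge metric on $U$. It is $(x,\bar y)$ on $\ell\oplus\bar\ell$, and $-(x,\bar y)$ on $N_s\otimes\C$. We claim that $\mathsf h=\mathsf h_0$ near $o$. On $U\cap D$ this follows from (M1) and uniqueness.

Let $x,L,w$ be as in (M2). Since $w$ is flat on $C_L$ up to sign, the functional $\mathsf h(-,w)$ is locally constant along $C_L$. Its value at $x$ is $-(-,w)$. So
\begin{equation}\label{eq:h}
\mathsf h_s(-,w)=-(-,w)
\end{equation}
on the branch of $\{(\ell,w)=0\}$ through $x$.

Choose $w_0\in N_o$ not proportional to $\delta$. Its hypersurface crosses $D$ transversally at $o$, and so do the hypersurfaces of nearby real vectors. By Lemma \ref{lem:dense} and continuity, \eqref{eq:h} holds for all $(s,w)$ near $(o,w_0)$ with $w\in N_s$. By linearity it holds for all $w\in N_s$. Self-duality now forces
\[\mathsf h=\mathsf h_0(e^{yJ}-,-),\]
where $y$ is a real function, and $J$ acts by $1,0,-1$ on $\ell$, $N_s$, $\bar\ell$ respectively.

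Let $\Theta_0$ be the Higgs field of $\mathsf h_0$. It satisfies $[J,\Theta_0]=-\Theta_0$ and $\Theta_0\wedge\Theta_0=0$. The Higgs field of $\mathsf h$ is the $(1,0)$ part of $-\frac12\mathsf h^{-1}d\mathsf h$, namely
\[\Theta=\tfrac12(1+e^y)\Theta_0-\tfrac12J\,\partial y.\]
The equation $\Theta\wedge\Theta=0$ becomes $\partial y\wedge\Theta_0=0$. But $\Theta_0$ is injective on the tangent space, whose dimension is $m\geq2$. Hence $y$ is constant. It vanishes on $D$, which proves the claim.

So the metrics for $\rho$ and $\rho'$, viewed as maps from $\tilde S$ to hermitian forms on $V_\C$, agree near $o$, and therefore everywhere. The identity $\mathsf h(\ell,\ell)=(\ell,\bar\ell)$ also continues. Thus $\ell(\tilde S)\subset\DD$, and $\mathsf h$ is everywhere the Hodge metric of $\ell$.

For $g\in\pi_1(S)$, the element $\rho(g)^{-1}\rho'(g)$ preserves an open set of Hodge metrics, hence all of them. So it commutes with the products of two Cartan involutions. These generate $\SO(V_\R)^0$, so the element is $\pm1$. Therefore $\rho(g)$ is a rational matrix times the square root of a rational number. This number defines a homomorphism $\pi_1(S)\to\Q^\times/\Q^{\times2}$ with finite image, and we pass to its kernel.
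\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that $\rho$ preserves a lattice.

Suppose $m=2$. The two rulings of $\cQ_V$ give representations $\rho_1,\rho_2$ in $\opn{PSL}_2(\C)$, which lift to $\opn{SL}_2(\C)$ on a finite cover. By (M1), both groups $\rho_i(\pi_1(D))$ are arithmetic Fuchsian groups. In particular the $\rho_i$ are Zariski dense. By \cite{CS} and \cite[Corollary B]{LPT}, each $\rho_i$ factors projectively either through a tautological representation of a polydisk Shimura orbifold, or through a morphism to an orbicurve.

In the first case its eigenvalues are algebraic integers. In the second case $D$ dominates the orbicurve. So every $\rho_i(g)$ has a power in $\rho_i(\pi_1(D))$, and again the eigenvalues are algebraic integers. Hence $\rho$ has traces in $\mathbb Z$. It is a sum of absolutely irreducible rational representations, so it preserves a lattice.

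Suppose $m>2$, and fix a prime $p$. By \cite[Theorem H]{CDY} there is a morphism $s_\rho$ from $S$ to a variety, which contracts a closed subvariety exactly when the monodromy on its normalization is bounded in $\opn{GL}(V_{\Q_p})$.

Take $x$ as in Lemma \ref{lem:dense}. Choose $m-2$ line bundles on $X_x$ whose vectors $w_j$, together with $\delta$, are linearly independent. Adding them to the $L_i$ gives a polarization of $X_x$ with $m=2$. By (R), the locus where they lift is a smooth surface $S'\to S$. It is a datum as in Setup \ref{setup} for the new polarization, after \'etale localization. By the case $m=2$ its monodromy is bounded, so $s_\rho$ contracts it to the point $s_\rho(x)$. By Lemma \ref{lem:dense} these surfaces are Zariski dense in $S$. So $s_\rho$ is constant, and $\rho$ is bounded at $p$. As this holds for all $p$, and $\pi_1(S)$ is finitely generated, $\rho$ preserves a lattice.

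After a finite cover, the image of $\rho$ lies in a torsion free arithmetic group $\Gamma_0\subset\SO(V_\R)^0$. By Borel's theorem \cite{Bo} the map $S\to\Gamma_0\backslash\DD$ is algebraic. It is \'etale at $o$, hence dominant. So $\Gamma:=\rho(\pi_1(S))$ has finite index in $\Gamma_0$. We shrink $S$ to make $\opn{per}$ \'etale, which does not change $\Gamma$.
\end{proof}

\section{Reduction Modulo a Prime}\label{sec:p}

\begin{dfn}
An irreducible closed subvariety $\Delta\subset S$ is \emph{commutative} if there is a finite \'etale cover $\Delta'$ of a smooth dense open subset of $\Delta$, and an equivalence $\cC|_{\Delta'}\cong\Perf(\mathcal Y,\cB)$. Here $\mathcal Y\to\Delta'$ is a smooth projective family of hyperk\"ahler varieties, and $\cB$ is an Azumaya algebra. We require that $L_0$ goes to $\cB$, and $L_1$ to a locally free module with ample determinant.
\end{dfn}

\begin{thm}[Commutative Divisors]\label{thm:comm}
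The commutative subvarieties of codimension at most one are Zariski dense in $S$.
\end{thm}

The proof takes up this section. We begin by recovering a sheaf of algebras from a family, in any characteristic.

\begin{lem}\label{lem:sheaf}
Let $B$ be a noetherian ring, $I$ a nilpotent ideal, and $Y$ smooth and projective over $B/I$. Let $\cC$ be a family over $B$ deforming $\Perf(Y)$, in which $\OO_Y$ lifts to an object $L_0$. Then $\cC\cong\Perf(\cA)$ for a sheaf $\cA$ of flat $B$-algebras deforming $\OO_Y$. The construction commutes with base change.
\end{lem}

\begin{proof}
Let $j:Y'\to Y$ be an affine open subset. The higher Ext groups from $j_*\OO$ to direct images of quasi-coherent sheaves on $Y'$ vanish. So by (O) the map $\OO_Y\to j_*\OO$ lifts, uniquely up to isomorphism, to a map $L_0\to P_{Y'}$ in the derived category of $\cC$.

For affine $Y''\subset Y'$, the map $\RHom(P_{Y'},P_{Y''})\to\RHom(L_0,P_{Y''})$ is invertible, as one checks on the $I$-adic graded pieces of $P_{Y''}$. Since $L_0$ is compact, the target is a flat $B$-module reducing to $\OO(Y'')$. Thus $\cA(Y'):=\opn{End}(P_{Y'})$ is a presheaf of flat algebras reducing to $\OO_Y$, and so it is a sheaf on affine open sets.

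An object $N\in\cC$ gives the perfect $\cA$-complex $Y'\mapsto\RHom(N,P_{Y'})$, and we send $N$ to its dual. This functor is an equivalence modulo $I$. By nilpotence it is fully faithful and takes a generator to a generator.
\end{proof}

Let $Z\subsetneq S$ be closed. Shrink $S$ and normalize the relative symplectic form $\sigma$ on $\mathcal X$ so that the bracket $[-,-]/\hbar$ along $D$ is $\sigma^{-1}$. Spread out all the data, including $Z$, over a smooth $\mathbb Z$-algebra $B\subset\C$. After localizing $B$, the following properties pass from characteristic $0$ to every geometric fiber:
\begin{itemize}
\item the Hodge and de Rham numbers, and the algebra $H^*(\OO)$, are those of $X$;
\item $\sigma$ is symplectic, $L_1$ is ample, and $\Omega^1$ has only scalar endomorphisms;
\item $D$ is irreducible, and $H^2_{\rm dR}$ is generically spanned by the $c_1(L_i)$, by $\sigma$, and by the iterated Gauss--Manin derivatives of $\sigma$.
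\end{itemize}
Choose a map $B\to k=\bar{\mathbb F}_p$ with $p>2n$. Lift it to an embedding $B\subset W:=W(k)$, and embed $W$ in $\C$ over $B$.

Consider the edge map $H^2_{\rm dR}\to H^0(\mathcal H^2_{\rm dR})$ of the family $\mathcal X_k\to D_k$. It is surjective, because the conjugate spectral sequence degenerates by a dimension count. It is horizontal, it kills Chern classes of line bundles, and its target has rank one. So it does not kill $\sigma$. Thus we can choose $d\in D(k)$, outside the closure of $Z\setminus D$, such that on $X_0:=\mathcal X_d$ the Cartier operator satisfies
\begin{equation}\label{eq:cartier}
\opn{C}(\sigma)\neq0.
\end{equation}

Let $R=W[[t_1,\dots,t_m]]$, with $t_m=\hbar$, be the completed local ring of $S_W$ at $d$. Lemma \ref{lem:sheaf} gives a sheaf $\cA$ of flat complete $R$-algebras on $X_0$, commutative modulo $\hbar$. It has the $R$-bilinear bracket $\{a,b\}:=[a,b]/\hbar$, which reduces to the symplectic bracket on $\OO=\OO_{X_0}$.

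For an open ideal $I\subset\m$, let $\cZ_I\subset\cA/I\cA$ be the kernel of this bracket. It is a central subalgebra, and $\cZ_\m=\OO^p$ is the structure sheaf of the Frobenius twist $X_0^{(1)}$. We call $I$ \emph{good} if $\cZ_I\to\OO^p$ is surjective. An ideal containing a good ideal is good. Induction on the length shows that, for good $I$, the sheaf $\cZ_I$ is a flat deformation of $\OO^p$ over $R/I$, and that it surjects onto $\cZ_{I'}$ for $I'\supset I$.

\begin{lem}\label{lem:center}
There is $\Phi\in\m\setminus\m^2$ such that $(\Phi)+\m^N$ is good for all $N$. Neither $\hbar$ nor $p$ vanishes in $R':=R/(\Phi)$.
\end{lem}

\begin{proof}
Let $I$ be good and $\m I\subset I'\subset I$. Lift a local section $z\in\cZ_I$ to $\tilde z\in\cA/I'\cA$. Then $\{\tilde z,-\}$ is a Poisson vector field on $X_0$ with coefficients in $I/I'$. Changing the lift adds an arbitrary hamiltonian vector field. By $\sigma$ and the Cartier isomorphism, Poisson fields modulo hamiltonian fields form the sheaf $\Omega^1_{X_0^{(1)}}$.

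The obstruction so defined is $R$-linear in $z$ and obeys the Leibniz rule. So it is a global derivation
\[\OO_{X_0^{(1)}}\to\Omega^1_{X_0^{(1)}}\otimes I/I'.\]
Since $\Omega^1$ has only scalar endomorphisms, it is $z\mapsto dz\otimes\varphi$ for a single element $\varphi\in I/I'$. Thus $I'+(\varphi)$ is the smallest good ideal between $I'$ and $I$.

Apply this to $\m^2\subset\m$, and call the result $\Phi_2$. The ideal $(p^2,t_1,\dots,t_m)$ is not good. Indeed, if $x^p+pg$ were in the kernel of the bracket, then $x^{p-1}dx$ would be exact. So the coefficient of $p$ in $\Phi_2\in\m/\m^2$ is nonzero.

Given $\Phi_N$, apply the construction to $I=(\Phi_N)+\m^N$ and $I'=\m I$. Since $\m^2$ is not good, $\varphi$ is a unit multiple of $\Phi_N$ modulo $\m^N$. Rescale it to get $\Phi_{N+1}$, and let $\Phi$ be the limit. The $t_i$ form a regular system of parameters of $R'$, so $\hbar\neq0$ there.

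Suppose that $p=0$ in $R'$. Then the kernel of $R\to k[\hbar]/(\hbar^p)$, $t_1,\dots,t_{m-1}\mapsto0$, is good. Work over this quotient, and let $\tilde x$ lift a local function $x$. We have
\[\{\tilde x^p,-\}=\hbar^{p-1}\{\tilde x,-\}^p.\]
So $\tilde x^p$ is in the kernel of the bracket modulo $\hbar^{p-1}$, and hence $\tilde x^p=z+\hbar^{p-1}g$ with $z$ in the kernel. Thus the hamiltonian field $\xi$ of $x$ has hamiltonian $p$-th power. The identity
\[\opn{C}\bigl(\iota_{\xi^p}\sigma-L_\xi^{p-1}\iota_\xi\sigma\bigr)=\iota_{\xi^{(1)}}\opn{C}(\sigma)\]
of \cite[Section 2]{BeK} shows that $\iota_{\xi^{(1)}}\opn{C}(\sigma)=0$ for all hamiltonian $\xi$. This contradicts \eqref{eq:cartier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
By Lemma \ref{lem:center} we get a flat formal lift $\cZ$ of $X_0^{(1)}$ to $R'$, over which $\cA/\Phi\cA$ is locally free of rank $p^{2n}$. The line bundle $\det_\cZ(L_1)\otimes\det_\cZ(L_0)^{-1}$ lifts the norm of $L_1|_{X_0}$, which is ample. Grothendieck's existence theorem gives a smooth projective $R'$-scheme $Y$, with a locally free algebra $\cB$ and its bracket. The functor $\cC_{R'}\to\Perf(Y,\cB)$ is fully faithful by the theorem on formal functions. Its image is admissible, and an object orthogonal to it has zero reduction. So it is an equivalence.

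Let $K$ be the fraction field of $R'$, which has characteristic $0$. We claim that $\cB$ is Azumaya at every point $y\in Y_K$. Choose a discrete valuation ring with fraction field $k(y)$, centered on the closed fiber. Over an extension $\kappa$ of its residue field, $\cB$ reduces to $\kappa[x_1,\dots,x_{2n}]/(x_1^p,\dots,x_{2n}^p)$ with a nondegenerate Poisson bracket. This algebra has no nontrivial Poisson ideals, and its Poisson center is $\kappa$. Since $\hbar\neq0$ in $K$, two-sided ideals of $\cB\otimes k(y)$ reduce to Poisson ideals of the same dimension, and central elements reduce to Poisson central ones. So $\cB\otimes k(y)$ is central simple.

The geometric fiber of $Y$ over $K$ has the Betti numbers of $X$, and its Hodge numbers are at most those of $X_0^{(1)}$. Hence they are equal, and Hodge cohomology commutes with base change. So this fiber is symplectic, and its algebra $H^*(\OO)$ is generated by one class of degree $2$. It is hyperk\"ahler by \cite[Appendix]{HN}.

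Since $R$ is flat over $S_W$, the image of $\opn{Spec}K$ in $S_{W[1/p]}$ has codimension at most one. It does not lie in $Z$, by the choice of $d$ and because $\hbar\neq0$. Spread out $(Y_K,\cB)$ and the equivalence over a variety dominating the closure of this image. Extend scalars to $\C$, and pass to a multisection. We obtain a commutative subvariety of codimension at most one that is not contained in $Z$.
\end{proof}

\section{Distribution of the Commutative Divisors}

In this section we assume that $S$ itself is not commutative. There are then infinitely many commutative divisors.

\begin{lem}\label{lem:special}
Near its general point, a commutative divisor $\Delta$ has an equation $(\ell,w)=0$, with $w\in V$ and $(w,w)<0$.
\end{lem}

\begin{proof}
Let $s\in\Delta$ be general, with $\cC_s\cong\Perf(Y,\cB)$. Let $P$ be a simple module supported at a point of $Y$. By Proposition \ref{prop:univ} and Lemma \ref{lem:order}, $\tau(P)$ is a unit times $g^n$, where $g\in\widehat\OO_{S,s}$ is the pullback of the equation of commutativity. It vanishes on $\Delta$, since $P$ lifts there.

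Suppose that $g=0$. Then the completed family is given by a gerbe on a commutative deformation of $Y$. The lifts of $L_0$ and $L_1$ provide an Azumaya algebra $\mathcal End(L_0)$ and an ample line bundle $\det\mathcal Hom(L_0,L_1)$. Algebraizing as in the proof of Theorem \ref{thm:comm} shows that $S$ is commutative, contrary to our assumption.

So by Theorem \ref{thm:quadric}(1), $\tau(P)$ is a nonzero section of $\OO_{\cQ_V}(n)$ that vanishes to order at least $n$ on $\ell(\Delta)$. Its divisor is invariant under $\pi_1(\Delta')$, since the class of $P$ is. Either this divisor is $n$ times a hyperplane section, or $m=2$ and it consists of lines from both rulings. In both cases a subgroup of finite index preserves a line in $V_\C$.

By Theorem \ref{thm:B}, $V$ is a polarized integral variation of Hodge structure. So its rank one local subsystems have finite monodromy \cite[4.2.8]{De}. Hence, on a finite cover of $\Delta'$, the invariant part of $V$ is a nonzero constant Hodge substructure \cite{Sc}. It cannot contain $\ell$, which varies along $\Delta$. So it is orthogonal to $\ell$, and we take $w$ in it.
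\end{proof}

Choose a dense Zariski open set $\cM^\circ\subset\cM$ over which $\opn{per}$ is a finite \'etale cover $S^\circ\to\cM^\circ$.

\begin{prop}[Density of Directions]\label{prop:dir}
Let $s\in S^\circ$, and let $w\neq0$ be a real vector orthogonal to $\ell(s)$. Arbitrarily close to $(s,w)$ there is a pair $(s',w')$, with $w'$ real and orthogonal to $\ell(s')$, such that the germ of $\{(\ell,w')=0\}$ at $s'$ lies in a commutative divisor.
\end{prop}

\begin{proof}
Fix $\ell_0\in\DD$ and a real $w_0\neq0$ orthogonal to it. Let $G=\SO(V_\R)^0$, and let $G_1\cong\SO(2,m-1)^0$ be the connected stabilizer of $w_0$. This is a maximal connected subgroup, generated by unipotent elements, and it lies in no proper parabolic subgroup. So by \cite{Ra,MS} (see also \cite{CU}), a proper closed $G_1$-invariant subset of $\cG:=\Gamma\backslash G$ is a finite union of closed orbits.

The map $g\mapsto g\ell_0$ makes $\cG$ a bundle over $\cM$ with connected fibers. Let $\cG^\circ$ be its restriction to $\cM^\circ$, and $\tilde\cG$ its pullback to $S^\circ$. Then $\tilde\cG\to\cG^\circ$ is a connected finite covering, and the $G_1$-orbits lift to a foliation of $\tilde\cG$. The trace of an orbit on $\cG^\circ$ is either empty, or connected and dense in the orbit, since its complement comes from a proper complex analytic subset.

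Let $\Sigma\subset\tilde\cG$ be the closure of the set of pairs $(s,g)$ such that the germ of $\{(\ell,gw_0)=0\}$ at $s$ lies in a commutative divisor. It is a union of leaves. We must show that $\Sigma=\tilde\cG$.

Let $\Sigma_k\subset\cG^\circ$ be the closed set of points with at least $k$ preimages in $\Sigma$. Its closure in $\cG$ is $G_1$-invariant. By Theorem \ref{thm:comm} and Lemma \ref{lem:special}, $\Sigma_1$ meets infinitely many orbits, so $\Sigma_1=\cG^\circ$. Take the largest $k$ with $\Sigma_k=\cG^\circ$. Then $\Sigma_{k+1}$ lies in finitely many closed orbits, which have real codimension $m+1\geq3$. Over their complement the covering remains connected. There $\Sigma$ is closed and has constant fiber cardinality, so it is also open. Hence it is everything.
\end{proof}

\section{The Torelli Theorem}

We use Verbitsky's Torelli theorem \cite{Ve2} in the following form, for which see \cite{Lo}. Suppose that $Y_t$, $0\leq t\leq1$, is a path of polarized hyperk\"ahler manifolds, and that parallel transport identifies the periods of $Y_0$ and $Y_1$. Then there is an isomorphism $Y_0\to Y_1$ isotopic to parallel transport.

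\begin{lem}\label{lem:loop}
Let $\Delta$ be commutative, with cover $\Delta'$. Consider a path in $\Delta'$, with endpoints over $s,s'\in S$, along which $\ell$ returns to its initial value in $\DD$. Then $\cC_s\cong\cC_{s'}$, and this equivalence extends to an \'etale neighborhood of $(s,s')$ in $S\times_\cM S$.
\end{lem}

\begin{proof}
Let $(Y_t,\cB_t)$ be the family along the path, and trivialize $H$ by parallel transport. Since $[\tau]=a\cdot\nu(\ell)$, the line $[\tau]$ returns to its initial value. On $H^{\rm ev}(Y_t,\C)$ it is integration against $\sigma_t^n$. The map $\opn{Sym}^nH^2\to H^{2n}$ is injective \cite{Ve1}, so $Y_0$ and $Y_1$ have the same period. We identify them by the Torelli isomorphism.

The algebras $\cB_0$ and $\cB_1$, of degree $k$ say, then have the same class in $H^2(Y_0,\mu_k)$ and the same rational characteristic classes. So $\cB_i=\mathcal End(E_i)$, for twisted bundles $E_0,E_1$ with trivial determinant on one gerbe, and $\opn{ch}(E_0)=\opn{ch}(E_1)$. The bimodule $\mathcal Hom(E_0,E_1)$ gives an equivalence $\cC_s\to\cC_{s'}$. It acts on $H^{\rm ev}(Y_0,\C)$ by $\opn{ch}(E_1)/\opn{ch}(E_0)=1$. In other words, it induces parallel transport on $H$.

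The two pullbacks of $\cC$ to the completion of $S\times_\cM S$ at $(s,s')$ are now formal deformations of the same category $\Perf(Y_0,\cB_0)$. They have the same period $a\cdot\nu(\ell)$. By Proposition \ref{prop:univ} and Lemma \ref{lem:emb} they are pulled back along the same map. So the equivalence lifts formally, and by (R) it extends to an \'etale neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The density assertion is clear if $S$ is commutative, and otherwise it follows from Proposition \ref{prop:dir}.

Consider those connected components of $S^\circ\times_{\cM^\circ}S^\circ$ on a dense Zariski open subset of which $\cC_s\cong\cC_{s'}$. Their union is an equivalence relation. The quotient $S^\natural$ of $S^\circ$ is a connected finite \'etale cover of $\cM^\circ$. We must show that it has degree one.

Let $Z$ be an irreducible divisor of $\cM$ that is disjoint from $\cM^\circ$. Take a small polydisk around a general point of $Z$, in which $Z=\{z=0\}$. Let $\Omega$ be a connected component of its preimage in $S^\circ$. This is a cyclic cover of the complement of $Z$, obtained by extracting a root of $z$. Let $\gamma$ be the deck transformation given by a loop around $Z$.

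We claim that some commutative subvariety $\Delta$ contains the preimage in $\Omega$ of a smooth hypersurface germ that crosses $Z$ transversally. This is clear if $S$ is commutative. Otherwise choose a real $w$ whose hypersurface $\{(\ell,w)=0\}$ passes through the center transversally to $Z$. This is possible since $m\geq2$. Apply Proposition \ref{prop:dir} at a point of $\Omega$ that lies over this hypersurface, close to the center. Near the center, the hypersurface of $w'$ is still smooth, connected, and transversal to $Z$. Its preimage in $\Omega$ is connected, and an open part of it lies in a commutative divisor $\Delta$. So all of it does, which proves the claim.

In this hypersurface take a general small disk transversal to $Z$. Its preimage in $\Omega$ lies in the open set covered by $\Delta'$. A loop around the center of the disk lifts to a path in $\Delta'$, with endpoints over $s$ and $\gamma s$. The polydisk lifts to $\DD$, so $\ell$ returns to its initial value. By Lemma \ref{lem:loop}, the component of $S^\circ\times_{\cM^\circ}S^\circ$ containing the graph of $\gamma$ belongs to our equivalence relation.

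Hence the loops around all such divisors $Z$ act trivially on the fibers of $S^\natural\to\cM^\circ$. As $\cM$ is smooth, this cover is defined by a subgroup of $\pi_1(\cM)=\Gamma$. That subgroup contains the image of $\pi_1(S^\circ)$, which is all of $\Gamma$ by the definition of $\Gamma$. So $S^\natural=\cM^\circ$. Shrinking $\cM^\circ$ completes the proof.
\end{proof}

Two problems are left open by our method.

\begin{que}
Does Theorem \ref{thm:C} hold over the whole image of $\opn{per}$? The proof gives no control over the specialization of the equivalences to the complement of $\cM^\circ$.
\end{que}

\begin{que}
A polarization in our sense requires Picard number at least $2$. Do Theorems \ref{thm:A}--\ref{thm:C} hold when $\Lambda$ is a positive definite plane of algebraic classes in $\tilde H$? Such a plane contains no vector $v(L)$, so other generators would be needed.
\end{que}

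\end{document}
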